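# Sharp Minkowski and Alexandrov–Fenchel inequalities without star-shapedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp Alexandrov–Fenchel inequality between $\int\sigma_k$ and area for every smooth bounded $(k+1)$-convex domain in $\mathbb R^{n+1}$, for all $n$ and $k$. No star-shapedness, symmetry or topological hypothesis is needed. In this class the inequality was known only with the non-sharp constants of Chang and Wang. For $k=1$ and $n\ge3$ we prove a stronger inequality, valid for all closed immersed hypersurfaces. It gives Minkowski's inequality whenever the scalar curvature is nonnegative.

## 1. Introduction

Let $\Sigma$ be a closed hypersurface in $\mathbb R^{n+1}$ with unit normal $\nu$, shape operator $A=d\nu$ and principal curvatures $\kappa_1\le\dots\le\kappa_n$. Write $\sigma_k$ for the $k$-th elementary symmetric function, $H=\sigma_1(A)$, $\|A\|=\max|\kappa_i|$ and $\omega_n=|S^n|$. A smooth bounded domain is *$k$-convex* if $\sigma_1(A),\dots,\sigma_k(A)\ge0$ on its boundary, for the outer normal.

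Boundaries of convex bodies satisfy
$$\int_\Sigma\sigma_k(A)\ \ge\ \binom nk\,\omega_n^{k/n}\,|\Sigma|^{(n-k)/n}.\tag{1}$$
The case $k=1$ is Minkowski's inequality. It is a long-standing problem whether a pointwise curvature condition weaker than convexity implies (1). Some condition is needed, because $\int H/\sqrt{|\Sigma|}$ takes every real value on surfaces in $\mathbb R^3$ [SW, Lemma 2.1].

### Previous results

Trudinger [T] proposed a proof for $k$-convex domains, but it is incomplete (see [GL]). To my knowledge, the best results are the following.

* **With a global hypothesis.** Guan and Li [GL] proved (1) for star-shaped $k$-convex domains. The case $k=1$ holds for outward-minimizing domains (Huisken; see [AFM]). There are recent sharp results for spiral-star-shaped domains [P1], axisymmetric hypersurfaces [P2], and $(n-1)$-convex hypersurfaces diffeomorphic to a sphere [P3].
* **In $\mathbb R^3$.** Minkowski's inequality was very recently proved for all closed embedded surfaces, with $|H|$ in place of $H$ [P4]; see also [P5, P6].
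* **In all dimensions, with only a curvature hypothesis.** Chang and Wang [CW1] proved (1) for $(k+1)$-convex domains with a non-sharp constant. In this class the sharp constant was known only for the weaker inequality comparing $\int\sigma_k$ with the enclosed volume ([CW2] for $k\le2$, and Qiu [Q] for all $k$).
* **With no hypothesis.** Brendle [B] proved $\int|H|\ge n|B^n|^{1/n}|\Sigma|^{(n-1)/n}$. Here the volume $|B^n|$ of the unit ball appears in place of the larger number $\omega_n$.

### New results

The first theorem determines the sharp constant in (1) on the whole class of Chang and Wang.

**Theorem 1.** *Let $1\le k\le n-1$, and let $\Sigma$ be the boundary of a smooth bounded $(k+1)$-convex domain $\Omega\subset\mathbb R^{n+1}$. Then (1) holds, with equality if and only if $\Omega$ is a ball.*

Together with the isoperimetric inequality, this implies the volume inequalities of [CW2, Q]. For $k=1$ we prove more.

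**Theorem 2.** *Let $n\ge3$ and $\delta_n=\min\{1,4\log n/n\}$. Every closed immersed hypersurface $\Sigma$ in $\mathbb R^{n+1}$ satisfies*
$$\int_\Sigma\max\{|H|,\ \delta_n\|A\|\}\ \ge\ n\,\omega_n^{1/n}|\Sigma|^{(n-1)/n}.$$
*Equality holds if and only if $\Sigma$ is a round sphere.*

**Corollary 3.** *Let $n\ge3$ and let $\Sigma$ be closed and immersed. The sharp inequality $\int|H|\ge n\omega_n^{1/n}|\Sigma|^{(n-1)/n}$ holds in each of these cases:*

1. *$\Sigma$ has nonnegative scalar curvature.*
2. *$\kappa_1+\dots+\kappa_p\ge0$ for some $p\le\max\{(n+1)/2,\ n-4\log n\}$.*

*With no hypothesis at all, $\int|A|\ge\sqrt n\,\omega_n^{1/n}|\Sigma|^{(n-1)/n}$, where $|A|^2=\sum\kappa_i^2$. Thus the round sphere minimizes $\int|A|$ for given area.*

*Proof.* In case 1, $\|A\|\le|A|\le|H|$. In case 2, $\kappa_p\ge0$ and $H\ge\kappa_{p+1}+\dots+\kappa_n$. Hence $\kappa_n\le H$ and
$$-\kappa_1\le(p-1)\kappa_p\le\frac{p-1}{n-p}H\le H/\delta_n.$$
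Finally, $\max\{|H|,\|A\|\}\le\sqrt n\,|A|$ always holds. ∎

**What is not proved.** We do not settle the conjecture that $k$-convexity alone implies (1). In particular, the mean-convex case, which would be $p=n$ above, remains open for $n\ge3$. Nor do we compare $\int\sigma_k$ with $\int\sigma_l$ for $l\ge1$.

### The idea

Our proof resembles an argument of Scharrer and West [SW, Section 8]. For a surface of revolution with profile angle $\theta$, they use the formula
$$\int H=2\pi\int(\sin\theta-\theta\cos\theta)\,ds$$
from [DHMT]. They then control its unfavourable part using the fact that the profile closes up. The formula is the divergence theorem for $\theta e$, where $e$ is the unit meridian vector. Its essential feature is that it uses the angle itself and not its sine.

We assume no symmetry and measure an angle from a variable direction, given by optimal transport of $\Sigma$ to $S^n$. Using the angle cancels exactly the cosine lost in the Jacobian of this transport. The transport can be two-valued, and closedness again supplies the remedy: one of the two transport rays must meet $\Sigma$ a second time.

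Optimal transport was applied to related inequalities in [C, CW1, BE]. Two-valued transport between hypersurfaces was studied by Gangbo and McCann [GM].

## 2. The transport potential and its rays

Let $F:\Sigma\to\mathbb R^{n+1}$ be a smooth immersion of a closed manifold. By scaling, **assume from now on that $|\Sigma|=\omega_n$**. For a general immersion, $\nu$ is chosen locally. For $\Sigma=\partial\Omega$ it is the outer normal. We write $M|_W$ for the restriction of a symmetric form $M$ to a subspace $W$.

Apply Kantorovich duality [V, Theorem 5.10] with cost $-\langle F(x),\xi\rangle$ on $\Sigma\times S^n$. It gives a coupling of the two area measures and a continuous function $v$ on $S^n$ with the following property. Put
$$U(z)=\max_{\xi\in S^n}\big(\langle z,\xi\rangle-v(\xi)\big),\qquad z\in\mathbb R^{n+1},$$
and let $\Xi(z)$ be the set of maximizers. Then the coupling is concentrated on the pairs $(x,\xi)$ with $\xi\in\Xi(x):=\Xi(F(x))$. Consequently
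$$|E|\le|\Xi(E)|\quad\text{for every Borel set }E\subset\Sigma.\tag{2}$$
Since $\langle\xi,\eta\rangle<1$ for distinct unit vectors, we also have
$$\xi\in\Xi(z),\ \ell>0\quad\Longrightarrow\quad\Xi(z+\ell\xi)=\{\xi\}.\tag{3}$$

The function $u=U\circ F$ is a supremum of a $C^2$-bounded family, so it is semiconvex. By Alexandrov's theorem it has a second-order expansion almost everywhere, and $D^2u$ is almost everywhere the approximate derivative of $\nabla u$.

Let $x$ be such a point and put $s=\sqrt{1-|\nabla u|^2}$. If $\xi\in\Xi(x)$, then $u-\langle F,\xi\rangle$ has a minimum at $x$. Therefore
$$\xi=\nabla u+t\nu,\qquad t=\pm s,\qquad B:=D^2u+tA\ge0.\tag{4}$$
So $\Xi(x)$ consists of one or both of the vectors $\xi^\pm=\nabla u\pm s\nu$.

If $s>0$, the orthogonal projection $\Pi:T_x\Sigma\to\xi^\perp$ has Jacobian $s$. Define an operator $\chi=\chi(x,\xi)\ge0$ on $\xi^\perp$ and a number $J=J(x,\xi)$ by
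$$\langle\chi\Pi w,\Pi w'\rangle=B(w,w'),\qquad J=s\det\chi=\frac{\det B}{s}.\tag{5}$$
Write $J^\pm=J(x,\xi^\pm)$.

**Lemma 4.** *Up to a null set, $\Sigma$ is the disjoint union of measurable sets $G_1,G_2$ on which $s>0$ and the following hold.*

1. *On $G_1$, $\Xi(x)$ has one element and $J\ge1$.*
2. *On $G_2$, $\Xi(x)$ has two elements and $J^++J^-\ge1+s$.*
3. *If $\Sigma=\partial\Omega$, there are an injective measurable map $y:G_2\to G_1$ and a function $b>0$ with $\int_{y(G_2)}f=\int_{G_2}(f\circ y)\,b$ for all measurable $f\ge0$. For $x\in G_2$ and $y=y(x)$,*
$$\Xi(y)=\{\xi^-\},\quad\chi(y,\xi^-)\le\chi(x,\xi^-),\quad b\,J(y,\xi^-)=J^-,\quad J^++J^-\ge1+b.$$

*Proof.* **Step 1: reduction to $C^1$ maps.** An almost everywhere approximately differentiable map agrees with a $C^1$ map off a set of arbitrarily small measure [F, 3.1.16]. Hence almost all of $\Sigma$ splits into countably many compact *pieces* $E$ such that, on each piece:

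* $\nabla u$ agrees with a $C^1$ tangent field whose covariant derivative is $D^2u$;
* either $s\equiv0$, or $s>0$ and the set of signs occurring in (4) is constant.

Each branch $\xi$ of $\Xi$ on $E$ then extends to a $C^1$ map from a neighbourhood of $E$ to $S^n$. If $s\equiv0$, we take the extension to be a unit tangent field.

If $s>0$, the tangential part of $d\xi$ is $B$, and $d\xi\perp\xi$. So $d\xi=\chi\Pi$, and $\xi$ has Jacobian $J$. On any single-valued piece, (2) and the area formula show that the Jacobian of $\xi$ is at least $1$ almost everywhere. This gives assertion 1.

**Step 2: pieces with $s\equiv0$ are null.** Suppose such a piece $E$ has positive measure. Apply Fubini's theorem in a flow box of $\xi$. We find an integral curve $\gamma$ such that $0$ belongs to, and is a density point of, $T=\{t:\gamma(t)\in E\}$, and $d\xi$ is invertible at $\gamma(0)$. As a curve in $\mathbb R^{n+1}$, $\gamma$ is $C^2$, has unit speed, and has $\kappa:=|\gamma''(0)|>0$.

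For $a<a'$ in $T$, the definition of $\Xi$ gives
$$\langle\gamma'(a),\gamma(a')-\gamma(a)\rangle\le U(\gamma(a'))-U(\gamma(a))\le\langle\gamma'(a'),\gamma(a')-\gamma(a)\rangle.$$
Use $\langle\gamma'(t),\gamma'(t')\rangle=1-\frac12|\gamma'(t)-\gamma'(t')|^2$ on both sides. As $a,a'\to0$ we obtain
$$U(\gamma(a'))-U(\gamma(a))=(a'-a)-\tfrac16(\kappa^2+o(1))(a'-a)^3.$$
Choose $0<a<a'$ in $T$ tending to $0$ with $a'/a\to2$. The increments over $[0,a]$ and $[a,a']$ add up to the increment over $[0,a']$. This forces $2\kappa^2=8\kappa^2$, a contradiction.

**Step 3: rays that return to $\Sigma$.** Let $E$ be a two-valued piece and $\xi$ one of its branches. Let $E^\xi$ be the set of $x\in E$ whose open ray $\{F(x)+\ell\xi(x):\ell>0\}$ meets $F(\Sigma)$.

The $C^1$ map $\Phi(x,\ell)=F(x)+\ell\xi(x)$ has Jacobian $s\det(\mathrm{Id}+\ell\chi)>0$ on $E\times(0,\infty)$. So it is a local diffeomorphism on an open neighbourhood $O$ of this set. Therefore
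$$Z=\{(x,\ell,y)\in O\times\Sigma:\ \Phi(x,\ell)=F(y)\}$$
is a $C^1$ manifold of dimension $n$, locally parametrized by $y$. By Sard's theorem, almost every $x$ is a regular value of the projection $(x,\ell,y)\mapsto x$ on $Z$. Thus almost all of $E^\xi$ splits into countably many Borel sets, on each of which
$$F(y(x))=F(x)+\ell(x)\xi(x)$$
for a $C^1$ function $\ell>0$ and a $C^1$ diffeomorphism $y$ between open subsets of $\Sigma$.

Differentiating and projecting to $\xi^\perp$ gives $\Pi\,dy=(\mathrm{Id}+\ell\chi)\Pi$. Hence the Jacobian $b$ of $y$ satisfies $b\ge s(x)$.

By (3), $\Xi(y(x))=\{\xi(x)\}$. For a Borel subset $E'$ of one of our sets, $E'$ and $y(E')$ are therefore disjoint, and $\Xi(E'\cup y(E'))=\Xi(E')$. Now (2) yields
$$\int_{E'}(1+b)\le\int_{E'}(J^++J^-).$$
So $J^++J^-\ge1+b\ge1+s$ almost everywhere on $E^\xi$.

Preimages of null sets under $y$ are null. Hence, for almost every $x$, the point $y(x)$ lies in $G_1$, in a piece with branch $\xi_1$, and $x$ is a density point of $\{\xi_1\circ y=\xi\}$. The chain rule then gives
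$$bJ(y,\xi)=J(x,\xi),\qquad\chi(y,\xi)=\chi(x,\xi)\big(\mathrm{Id}+\ell\chi(x,\xi)\big)^{-1}\le\chi(x,\xi).$$

**Step 4: closedness.** Let $x$ lie in a two-valued piece, and suppose first that $F(x)$ has only one preimage. The two rays leave $F(x)$ on opposite sides of the hypersurface. The mod 2 winding number of $F$ differs on these sides, is locally constant off $F(\Sigma)$, and vanishes near infinity. So one of the open rays meets $F(\Sigma)$, and Step 3 applies.

The remaining points are covered by countably many sets $V\cap F^{-1}(F(V'))$, where $V,V'$ are disjoint open sets on which $F$ is an embedding. A Borel subset of such a set has a copy in $V'$ with the same area and the same image under $\Xi$. So (2) gives $J^++J^-\ge2$ at almost every two-valued point there. This proves assertion 2.

If $\Sigma=\partial\Omega$, the ray in direction $\xi^-$ enters $\Omega$ and must meet $\Sigma$ again. Step 3 with $\xi=\xi^-$ gives all of assertion 3 except injectivity. If $y(x)=y(x')$, then $\xi^-(x)=\xi^-(x')$, and $x,x'$ lie on one line with this direction. Both points are two-valued, so by (3) neither lies on the open ray of the other. Hence $x=x'$. ∎

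## 3. Smoothing

Call a smooth function $w$ on $\Sigma$ *admissible* if at each point there is a number $t$ with
$$|\nabla w|^2+t^2<1,\qquad D^2w+tA\ge0.$$

**Lemma 5.** *There are admissible functions $u_j$ with $(\nabla u_j,D^2u_j)\to(\nabla u,D^2u)$ almost everywhere.*

*Proof.* Take $\lambda,\rho>0$ with $\lambda(1+\rho\max|F|)<1$, and put $w=\lambda(u+\rho|F|^2/2)$. We use the Riemannian convolution of Greene and Wu [GW]. For $a\in\mathbb R^{n+1}$ let $\phi_a(x)=\exp_x(a^\top)$, where $a^\top$ is the tangential part. With a radial mollifier $\eta_\varepsilon$, set
$$w_\varepsilon=\int(w\circ\phi_a)\,\eta_\varepsilon(a)\,da.$$
This operator has a smooth kernel supported within distance $\varepsilon$ of the diagonal, with $j$-th derivatives $O(\varepsilon^{-n-j})$. On smooth functions it converges to the identity in $C^2$. Subtracting a smooth function with the same second-order expansion, we see that $\nabla w_\varepsilon\to\nabla w$ and $D^2w_\varepsilon\to D^2w$ wherever $w$ has such an expansion.

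Fix $x$, and choose $\xi_a\in\Xi(\phi_a(x))$ measurably in $a$. The functions
$$f_a=\lambda\big(\langle F,\xi_a\rangle-v(\xi_a)+\rho|F|^2/2\big)$$
are uniformly bounded in $C^3$. They satisfy $f_a\le w$, with equality at $\phi_a(x)$. So $\int(f_a\circ\phi_a)\eta_\varepsilon\,da$ touches $w_\varepsilon$ from below at $x$. Also $f_a\circ\phi_a=f_a+O(\varepsilon)$ in $C^2$. With $\zeta=\lambda\big(\int\xi_a\eta_\varepsilon\,da+\rho F(x)\big)$, we obtain, uniformly in $x$,
$$\nabla w_\varepsilon=\zeta^\top+O(\varepsilon),\qquad D^2w_\varepsilon+\langle\zeta,\nu\rangle A\ge(\lambda\rho-O(\varepsilon))\,\mathrm{Id}.$$
Since $|\zeta|\le\lambda(1+\rho\max|F|)<1$, the function $w_\varepsilon$ is admissible for small $\varepsilon$.

Finally let $(\lambda,\rho)\to(1,0)$. Along a diagonal sequence the first and second derivatives converge in measure, and along a subsequence they converge almost everywhere. ∎

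For any function $w$ with $|\nabla w|<1$, write
$$\nabla w=\sin\alpha\;e,\qquad s=\cos\alpha,\qquad0\le\alpha<\pi/2,\qquad|e|=1.$$
Where $\alpha=0$, the unit tangent vector $e$ is arbitrary.

## 4. Proof of Theorem 2

Put $\delta=\delta_n$ and $h=\max\{|H|,\delta\|A\|\}$. For admissible $w$ consider
$$X=(1-\delta)\nabla w+\delta\,\alpha e=\varphi\,\nabla w,\qquad\varphi=1-\delta+\delta\frac{\alpha}{\sin\alpha}.$$
This field is smooth, because $\varphi$ is a smooth function of $|\nabla w|^2$. We have $\operatorname{div}X=\operatorname{tr}(L\,D^2w)$, where
$$L=\varphi\,(\mathrm{Id}-e\otimes e)+(1-\delta+\delta/s)\,e\otimes e>0.$$
Now
$$sL=s\varphi\,\mathrm{Id}+\delta(1-\alpha\cot\alpha)\,e\otimes e,\qquad0\le s\varphi\le\alpha\cot\alpha\le1.$$
Hence $|s\operatorname{tr}(LA)|\le h$, and therefore
$$h+\operatorname{tr}(L\,D^2w)\ \ge\ \operatorname{tr}\big(L(D^2w+tA)\big)\qquad\text{whenever }|t|\le s.\tag{6}$$

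For $w=u_j$, the left side of (6) is nonnegative and has integral $\int h$. Since $s>0$ almost everywhere for $u$, Fatou's lemma gives
$$\int h\ \ge\ \int\big(h+\operatorname{tr}(L\,D^2u)\big).$$
By Lemma 4, at almost every point some $\xi\in\Xi(x)$ has $J\ge(1+s)/2$. Apply the algebraic inequality (6) with the corresponding $B$, and then the arithmetic–geometric mean inequality:
$$h+\operatorname{tr}(L\,D^2u)\ \ge\ \operatorname{tr}(LB)\ \ge\ n(\det L\det B)^{1/n}\ \ge\ n\,\Psi^{1/n},$$
where
$$\Psi=\varphi^{\,n-1}\big((1-\delta)s+\delta\big)\frac{1+s}{2}.$$
At $\alpha=0$ we have $\Psi=1$. We claim that $\Psi>1$ for $\alpha>0$.

If $\delta=1$, then $n\ge3$ gives
$$\Psi\ge\Big(\frac{\alpha}{\sin\alpha}\Big)^2\cos^2\frac\alpha2=\Big(\frac{\alpha}{2\sin(\alpha/2)}\Big)^2>1.$$

If $\delta<1$, then $n\ge9$. Put $q=1-s$. Since $\alpha/\sin\alpha\ge1+\alpha^2/6\ge1+q/3$,
$$\Psi\ge P(q):=(1+\delta q/3)^{n-1}\big(1-(1-\delta)q\big)(1-q/2).$$
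The function $\log P$ is concave on $[0,1]$ and vanishes at $0$. Using $1+\delta/3\ge(4/3)^\delta$ and $\frac89\cdot4\log\frac43>1$, we find
$$P(1)\ge\tfrac\delta2(4/3)^{\delta(n-1)}\ge\tfrac\delta2\,n=2\log n>1.$$
This proves the claim. Hence $\int h\ge n|\Sigma|=n\omega_n$, as required.

If equality holds, then $\alpha=0$ almost everywhere, so $u$ is locally constant. Then $B=\pm A\ge0$ satisfies $\det B\ge1$ and $\operatorname{tr}B=n$, which forces $A=\pm\mathrm{Id}$. Each component of $\Sigma$ is therefore a unit sphere, and $|\Sigma|=\omega_n$ allows only one. Conversely, round spheres give equality. ∎

## 5. The angle formula for $\sigma_k$

From now on $\Sigma=\partial\Omega$. A prime denotes restriction of a form to $W=e^\perp\subset T_x\Sigma$. For $w$ with $|\nabla w|<1$, put
$$B_+=D^2w+sA,\qquad S_\beta=\frac{\sin\beta\;B_+'+\sin(\alpha-\beta)\,A'}{\sin\alpha},$$
$$Q[w]=\frac{\sigma_k(B_+)-\sin^2\alpha\;\sigma_k(B_+')}{s}+(k+1)\int_0^\alpha\sin\beta\;\sigma_k(S_\beta)\,d\beta.$$
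At $\alpha=0$ this means $Q=\sigma_k(B_+)$. The expression $Q$ is continuous in $(\nabla w,D^2w)$.

Suppose $\chi$ and $B$ are related by (5). In suitable orthonormal bases, the matrix of $\chi$ is that of $B$ with the row and column of $e$ divided by $s$. Summing principal minors gives
$$\chi|_W=B',\qquad s\,\sigma_k(\chi)=\frac{\sigma_k(B)-\sin^2\alpha\;\sigma_k(B')}{s}.\tag{7}$$

**Lemma 6.** *If $w$ is smooth and $|\nabla w|<1$, then $\int_\Sigma Q[w]=\int_\Sigma\sigma_k(A)$.*

*Proof.* The unit vector field $N_\tau=\cos(\tau\alpha)\nu+\sin(\tau\alpha)e$ is smooth in $(x,\tau)\in\Sigma\times[0,1]$. Use orthonormal tangent frames with $\det(\nu,e_1,\dots,e_n)=1$. The signed volume
$$\mathcal V(f)=\frac1{n+1}\int\det(f,\partial_1f,\dots,\partial_nf)$$
of a smooth map $f:\Sigma\to\mathbb R^{n+1}$ has first variation $\int\det(\dot f,\partial_1f,\dots,\partial_nf)$.

Let $V(\tau,r)=\mathcal V(F+rN_\tau)$, which is a polynomial in $r$. We have $dN_0=A$ and $dN_1=\chi_+\Pi$, where $\chi_+$ corresponds to $B_+$ by (5). Thus
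$$\partial_rV(0,r)=\int\det(\mathrm{Id}+rA),\qquad\partial_rV(1,r)=\int s\det(\mathrm{Id}+r\chi_+).$$

To compute $\partial_\tau V$, take $e_1=e$, and put $\beta=\tau\alpha$ and $N^*=-\sin\beta\,\nu+\cos\beta\,e$. In the positively oriented basis $(N_\tau,N^*,e_2,\dots,e_n)$:

* $\partial_\tau N_\tau=\alpha N^*$;
* the $N_\tau$-component of $e_i+r\partial_iN_\tau$ is $\sin\beta$ for $i=1$, and $0$ otherwise;
* $\langle\partial_iN_\tau,e_j\rangle=\cos\beta\,A_{ij}+\frac{\sin\beta}{\sin\alpha}(D^2w)_{ij}=(S_\beta)_{ij}$ for $i,j\ge2$.

It follows that $\partial_\tau V=-r\int\alpha\sin\beta\,\det(\mathrm{Id}+rS_\beta)$. Integrating in $\tau$,
$$V(0,r)=V(1,r)+r\int_\Sigma\int_0^\alpha\sin\beta\,\det(\mathrm{Id}+rS_\beta)\,d\beta.$$
Compare the coefficients of $r^{k+1}$ and use (7). ∎

The next lemma is where $(k+1)$-convexity enters.

**Lemma 7.** *Suppose $\sigma_1(A),\dots,\sigma_{k+1}(A)\ge0$ and $B\ge0$. Write*
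$$\sigma_k(B+rA)=\sum_{i=0}^kP_ir^i,\qquad\sigma_k(B'+rA')=\sum_{i=0}^kP_i'r^i.$$
*Then all $P_i$ and $P_i'$ are nonnegative, and $P_1'\le2P_1$.*

*Proof.* Write $B=\sum_av_a\otimes v_a$. For a set $S$ of indices, let $v_S=\bigwedge_{a\in S}v_a$, and let $Y_S$ be the orthogonal complement of these vectors. For symmetric $M$,
$$\det(M+B)=\sum_S|v_S|^2\det(M|_{Y_S}).$$
Indeed, for invertible $M$ the left side equals $\det M\,\sum_S\det(\langle M^{-1}v_a,v_b\rangle)_{a,b\in S}$, and Jacobi's identity for complementary minors applies. The general case follows by continuity.

Take $M=\lambda\,\mathrm{Id}+rA$, and do the same on $W$ with the projections of the $v_a$. Comparing coefficients gives
$$P_i=\sum_{|S|=k-i}|v_S|^2\,\sigma_i(A|_{Y_S}),\qquad P_i'=\sum_{|S|=k-i}|v_S\wedge e|^2\,\sigma_i(A|_{Y_S\cap W}).$$

If a symmetric form has $\sigma_1,\dots,\sigma_m\ge0$, then its restriction to a hyperplane has $\sigma_1,\dots,\sigma_{m-1}\ge0$. This is the standard nonnegativity of the Newton tensors on the closed Gårding cone [CNS]. So, in the terms with nonzero coefficient, $A|_{Y_S}$ has $\sigma_1,\dots,\sigma_{i+1}\ge0$, and $A|_{Y_S\cap W}$ has $\sigma_i\ge0$. Hence $P_i,P_i'\ge0$.

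For $i=1$, the conditions $\sigma_1,\sigma_2\ge0$ give $\|A|_{Y_S}\|\le\operatorname{tr}(A|_{Y_S})$. Therefore $\operatorname{tr}(A|_{Y_S\cap W})\le2\operatorname{tr}(A|_{Y_S})$. Since $|v_S\wedge e|\le|v_S|$, we conclude that $P_1'\le2P_1$. ∎

Define
$$g(\alpha)=\frac{k}{\sin^k\alpha}\int_0^\alpha\sin^{k-1}\beta\,d\beta,\qquad g(0)=1.$$
Inserting a factor $\cos\beta$ in the integral would give $1$, so $g(\alpha)>1$ for $\alpha>0$.

**Lemma 8.** *Let $\Omega$ be $(k+1)$-convex. If $|t|\le s$ and $B=D^2w+tA\ge0$ at a point, then*
$$Q[w]\ \ge\ g\,\sigma_k(B')+\frac{\sigma_k(B)-\sigma_k(B')}{s}\ \ge\ 0.$$

*Proof.* We have $B_+=B+\mu A$ with $\mu=s-t\in[0,2s]$. If $\alpha=0$, Lemma 7 gives the claim directly. Otherwise, on $(0,\alpha)$ put
$$z=\frac{\sin(\alpha-\beta)}{\sin\beta},\qquad dm=(k+1)\frac{\sin^{k+1}\beta}{\sin^k\alpha}\,d\beta.$$
Elementary integration gives
$$c:=\int dm=g-s,\qquad d:=\int z\,dm=\sin^2\alpha-sc.$$
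In particular $0\le d\le1$. Since $S_\beta=\frac{\sin\beta}{\sin\alpha}\big(B'+(\mu+z)A'\big)$,
$$Q[w]=\sum_{i=0}^k\left[\frac{\mu^i}{s}P_i+\Big(\int(\mu+z)^i\,dm-\frac{\mu^i\sin^2\alpha}{s}\Big)P_i'\right].$$
The term $i=0$ is the asserted lower bound. It is nonnegative because the principal minors of $B$ are.

For $i\ge1$, the bound $\mu\le2s$ gives
$$(\mu+z)^i\ge\mu^i+i\mu^{i-1}z\ge\mu^i\Big(1+\frac{iz}{2s}\Big).$$
So the $i$-th term is at least
$$\frac{\mu^i}{s}\Big[P_i+\Big(\frac i2-1\Big)d\,P_i'\Big].$$
This is nonnegative by Lemma 7. For $i=1$ we use $d\le1$ and $P_1'\le2P_1$. ∎

## 6. Proof of Theorem 1

Put $C=\binom nk$ and $Q=Q[u]$, where $u$ is the transport potential. By Lemmas 6 and 8, the functions $Q[u_j]$ are nonnegative and have integral $\int\sigma_k(A)$. By Lemma 5 and Fatou's lemma,
$$\int\sigma_k(A)\ge\int Q.$$
It remains to show that $\int Q\ge C|\Sigma|$.

By Lemma 8 and (7), for $x\in G_1\cup G_2$ and every $\xi\in\Xi(x)$,
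$$Q(x)\ \ge\ g\,\sigma_k(\chi|_W)+s\big(\sigma_k(\chi)-\sigma_k(\chi|_W)\big).\tag{8}$$
We also use a weighted Maclaurin inequality. For $\chi\ge0$, any hyperplane $Y$, and $a,a'\ge0$,
$$a\,\sigma_k(\chi|_Y)+a'\big(\sigma_k(\chi)-\sigma_k(\chi|_Y)\big)\ \ge\ C\,a^{1-k/n}(a'\det\chi)^{k/n}.\tag{9}$$
This is trivial for $a=0$. For $a>0$, multiply the row and column of $\chi$ normal to $Y$ by $\sqrt{a'/a}$, and apply $\sigma_k\ge C\det^{k/n}$.

**Single-valued points.** On $G_1$, (8) and (9) give
$$Q\ge C\,g^{1-k/n}J^{k/n}\ge C.\tag{10}$$
The inequality is strict if $\alpha>0$.

**Two-valued points.** Let $x\in G_2$, and let $y=y(x)$ and $b$ be as in Lemma 4. We estimate $Q(x)$ and $Q(y)$ together. Subscripts indicate the point.

We have $J^-=bJ_y\ge b$ and $J^++J^-\ge1+b$. So the number $\theta=\min\{1,J^--b\}$ lies in $[0,1]$ and satisfies
$$J^+\ge1-\theta,\qquad J^-\ge b+\theta.$$
Apply (8) at $x$ with $\xi^+$. Set aside the fraction $\theta$ of its first term, and apply (9) to the rest:
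$$Q(x)\ \ge\ C(1-\theta)\,g_x^{1-k/n}+\theta g_x\,\sigma_k(B_+').\tag{11}$$

Let $\chi_y=\chi(y,\xi^-)$, and let $p$ be the value of $\sigma_k$ on its $n-1$ smallest eigenvalues. By Cauchy interlacing, $p$ is the minimum of $\sigma_k(\chi_y|_Y)$ over hyperplanes $Y\subset(\xi^-)^\perp$.

At $x$ we have $B_+=B_-+2s_xA$, where $B_-=D^2u-s_xA\ge0$. Lemma 7 and the inequality $\chi(x,\xi^-)\ge\chi_y$ give
$$\sigma_k(B_+')\ge\sigma_k(B_-')\ge\sigma_k(\chi_y|_{W_x})\ge p.$$
Since $g_y\ge s_y$, inequality (8) at $y$ gives
$$Q(y)\ge g_y\,p+s_y\big(\sigma_k(\chi_y)-p\big).$$
Combine these estimates and apply (9) with a minimizing hyperplane. Because $bs_y\det\chi_y=J^-$, we obtain
$$\begin{aligned}\theta g_x\,\sigma_k(B_+')+b\,Q(y)&\ge(\theta g_x+bg_y)\,p+bs_y\big(\sigma_k(\chi_y)-p\big)\\&\ge C(\theta g_x+bg_y)^{1-k/n}(J^-)^{k/n}\\&\ge C(\theta+b).\end{aligned}$$
Together with (11), this gives
$$Q(x)+b\,Q(y)\ \ge\ C(1+b).\tag{12}$$
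The inequality is strict unless $g_x=g_y=1$.

**Conclusion.** Integrate (12) over $G_2$, and (10) over $G_1\setminus y(G_2)$. By the change of variables in Lemma 4,
$$\int_\Sigma\sigma_k(A)\ \ge\ \int_\Sigma Q\ \ge\ C\big(|G_2|+|y(G_2)|+|G_1\setminus y(G_2)|\big)=C\omega_n.$$
This is (1).

If equality holds, then $\alpha=0$ almost everywhere, so $u$ is locally constant. Wherever $-\nu\in\Xi(x)$, (4) gives $A\le0$. Since $H\ge0$, this means $A=0$ and $J^-=0$. That is impossible on $G_1$, where $J\ge1$, and on $G_2$, where $J^-\ge b>0$.

Hence, almost everywhere, $\Xi=\{\nu\}$, $A\ge0$, $\det A\ge1$ and $\sigma_k(A)=C$. Equality in Maclaurin's inequality gives $A=\mathrm{Id}$. As $|\Sigma|=\omega_n$, the domain $\Omega$ is a unit ball. Conversely, balls give equality. ∎
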